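\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\arr}{\longrightarrow}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}
\title{Groups of type $F_\infty$ associated with expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nekrashevych's conjecture that the group $\V_G$ is of type
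$F_\infty$ for every contracting self-similar group $G$. The same holds
for all full contracting rational similarity groups, and for the
commutator subgroups of all these groups. In particular, an expanding
self-covering of a compact path connected space is determined up to
conjugacy by a simple group of type $F_\infty$. The proofs rest on a
necessary and sufficient condition for a purely infinite full group to be
of type $FP_n$, which we make explicit for the groups $\V_G$ of all finite
automata.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An expanding map is described by a finite amount of combinatorial data,
and one expects this to show in the groups built from it. V.~Nekrashevych
\cite{nek} attached a group $\V_f$ to every expanding self-covering $f$ of
a compact path connected metric space. He proved that $\V_f$ is finitely
presented, that its commutator subgroup $\V_f'$ is simple, and that $\V_f$
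determines $f$ up to topological conjugacy. His finite presentation is
valid for the group $\V_G$ of any contracting self-similar group $G$.

Finite presentation is the second term of a sequence of conditions. A
group is of \emph{type $F_n$} if it has a classifying space with finite
$n$-skeleton, and of \emph{type $F_\infty$} if this holds for all $n$. It
is asked in~\cite{nek} whether $\V_f$ is of type $F_\infty$. The same
statement for all contracting $G$ is known as Nekrashevych's conjecture.
J.~Belk, C.~Bleak, F.~Matucci, and M.~Zaremsky
\cite[Question~1.2]{bbmz} extended the question to full contracting
rational similarity groups, the class they used to embed hyperbolic groups
into finitely presented simple groups. We answer all three questions.

\begin{theorem}
\label{th:main}
Let $\Gamma$ be one of the following groups:
\begin{enumerate}
\item $\V_G$, for a contracting self-similar group $G$;
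\item a full contracting rational similarity group;
\item $\V_f$, for an expanding self-covering $f$ of a compact metric space
in which all backward orbits are dense.
\end{enumerate}
Then every subgroup $N$ such that $\Gamma'\le N\le\Gamma$ is of type
$F_\infty$.

If $f_1, f_2$ are expanding self-coverings, of degree at least two, of
compact path connected metric spaces, then the simple groups $\V_{f_1}'$
and $\V_{f_2}'$ are isomorphic if and only if $f_1$ and $f_2$ are
topologically conjugate.
\end{theorem}

The index of $\Gamma'$ is often infinite. For instance, this is so for the
doubling map of the circle and for all hyperbolic post-critically finite
quadratic polynomials~\cite{nek}. So the statement about $\Gamma'$ is not a
formal consequence of the statement about $\Gamma$.

Let us recall the definition of $\V_G$. Let $X$ be a finite alphabet,
$|X|\ge 2$, and let $S_v:w\mapsto vw$, for $v\in X^*$, be the prefix maps
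of the space $X^\omega$ of infinite words. A group $G$ of automorphisms of
the tree $X^*$ is \emph{self-similar} if for all $g\in G$ and $v\in X^*$ we
have $gS_v=S_{g(v)}g|_v$ for some $g|_v\in G$, called a \emph{section} of
$g$. It is \emph{contracting} if there is a finite set $\nuke$ containing
all but finitely many of the sections $g|_v$, $v\in X^*$, of each $g\in G$.
The smallest such set is the \emph{nucleus}. The group $\V_G$ consists of
the homeomorphisms of $X^\omega$ that are locally of the form
$S_ugS_v^{-1}$ with $g\in G$. For path connected spaces, $\V_f$ is the
group $\V_G$ of the iterated monodromy group of $f$, which is contracting.

Several cases of the conjecture were known. K.~Brown~\cite{brown87} treated
trivial $G$, D.~Farley and B.~Hughes~\cite{fh} finite $G$, and J.~Belk and
F.~Matucci~\cite{bm} the Grigorchuk group. R.~Skipper and
M.~Zaremsky~\cite{sz} treated the \v{S}uni\'c groups and the groups $G$
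that are themselves of type $F_\infty$. J.~Belk, J.~Hyde, and
F.~Matucci~\cite{bhm} treated groups of bounded automata. H.~Matui
\cite{matui} proved that the full groups of irreducible shifts of finite
type are of type $F_\infty$. It is also known that $\V_G$ inherits type
$F_n$ and its homological version $FP_n$ from $G$, see~\cite{swz,lsw}.
Contracting groups, however, are typically not finitely presented.

We deduce Theorem~\ref{th:main} from a general criterion. Call a
pseudogroup on a Cantor set \emph{purely infinite} if it embeds every
clopen set into every non-empty clopen set. The isomorphism classes of
non-empty clopen sets then form an abelian group $K$. The groups
$\F(U)=C(U, \Z)$ of continuous functions form a module over the category of
clopen sets and their embeddings. (Section~\ref{s:full} has the details.)

\begin{theorem}
\label{th:criterion}
Suppose that the topological full group $\Gamma$ of a purely infinite
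pseudogroup is finitely generated, and let $n\ge 1$. The following
conditions are equivalent.
\begin{enumerate}
\item The module $\F$ is of type $FP_n$.
\item The group $K$ is finitely generated, and $\Gamma$ is of type $FP_n$.
\item The group $K$ is finitely generated, and every group between
$\Gamma'$ and $\Gamma$ is of type $FP_n$.
\end{enumerate}
\end{theorem}

For groups generated by finite automata, contracting or not, the criterion
can be stated in terms of $G$ alone. Let $G$ be generated by a finite set
$A=A^{-1}\ni 1$ that is closed under taking sections. The \emph{Rips
complex} $R_r$ is the chain complex whose basis in degree $k$ consists of
the tuples $(g_0, \ldots, g_k)\in G^{k+1}$ with $g_ig_j^{-1}\in A^r$ for
all $i, j$. Since
\begin{equation}
\label{eq:sections}
g|_v(h|_v)^{-1}=(gh^{-1})|_{h(v)},
\end{equation}
taking sections of all entries is a chain map $z\mapsto z|_v$ of $R_r$.

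\begin{theorem}
\label{th:automata}
For such $G$, the group $\V_G$ is of type $FP_n$ if and only if for every
$r$ there exists $r'\ge r$ with the following property. If $z$ is a reduced
cycle of $R_r$ of degree less than $n$, then $z|_v$ is a boundary in
$R_{r'}$ for all sufficiently long words $v$.
\end{theorem}

With $z$ in place of $z|_v$, this is Brown's criterion for $G$ itself. A
necessary condition was found in~\cite{swz} for \emph{persistent} actions,
in which $g|_x=g$ for a fixed letter $x$ and all $g$.

Both criteria are homological. We take finite presentation of $\Gamma$ from
\cite{nek} and~\cite{bbmz}, and we reduce the last claim of
Theorem~\ref{th:main} to the classification in~\cite{nek}. Some assumption
such as path connectedness is needed in that claim, since non-conjugate
shifts of finite type can have isomorphic full groups~\cite{mm}.

The paper is organized as follows. In Section~\ref{s:full} we show that
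finiteness properties pass from $\Gamma$ to $\Gamma'$ and to clopen
subsets. Sections~\ref{s:algebras} and~\ref{s:criterion} contain the proof
of Theorem~\ref{th:criterion}. In Section~\ref{s:contracting} we construct
resolutions of $\F$, and the last section deals with the classification.

The idea of the proof of Theorem~\ref{th:criterion} is to resolve $\Z$ over
the full groups of all clopen sets at once, by a free graded commutative
algebra in which multiplication is disjoint union. We build it by J.~Tate's
method of killing cycles~\cite{tate}. Its module of differentials resolves
$\F$, and a Hurewicz theorem, as in the homology of commutative
rings~\cite{quillen}, shows that $\F$ tells us how many generators are
needed. A filtration modeled on those of~\cite{brown87,stein} then shows
that finitely many generators of the algebra are enough for finiteness over
the group. Multiplicative cell structures are used to study families of
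groups in~\cite{gkrw}, and disjoint union is used to compute homology of
full groups in~\cite{sw,li}.

\section{Purely infinite full groups}
\label{s:full}

\subsection{Definition}

Let $\G$ be a pseudogroup on a Cantor set $\X$. Thus $\G$ is a set of
homeomorphisms between open subsets of $\X$ that contains the identity and
is closed under compositions, inverses, restrictions, and unions. The
letters $U, W, D$ denote clopen subsets of $\X$, and partitions are finite
partitions into non-empty clopen sets.

An \emph{embedding} $U\arr W$ is an element of $\G$ with domain $U$ and
image in $W$. It is an \emph{isomorphism} if it is onto. Let $\Gamma_U$ be
the group of isomorphisms $U\arr U$. Extending its elements by the
identity, we regard it as a subgroup of the \emph{topological full group}
$\Gamma=\Gamma_{\X}$.

\begin{defi}
The pseudogroup $\G$ is \emph{purely infinite} if every clopen set has an
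embedding into every non-empty clopen set.
\end{defi}

We assume this until the end of Section~\ref{s:criterion}. Any finite
family of clopen sets can then be embedded into a given non-empty one with
disjoint images that do not cover it. So the isomorphism classes $[U]$ of
non-empty clopen sets form a commutative semigroup $K$ under disjoint
union, in which every equation $a+x=b$ is solvable. Hence $K$ is a group.
(The argument goes back to J.~Cuntz~\cite{cuntz}.) We put $[\emptyset]=0$.
The following facts are standard, cf.~\cite{matui}.

\begin{lemma}
\label{lem:basic}
\begin{enumerate}
\item If $W\subsetneq U$, then every non-surjective embedding $W\arr U$
extends to an element of $\Gamma_U$.
\item If $W\subsetneq U$, then $W\subset W'\subsetneq U$ for some $W'$
isomorphic to $\X$.
\item If $U\cap W\ne\emptyset$, then $\Gamma_U$ and $\Gamma_W$ generate
$\Gamma_{U\cup W}$.
\item If $W\ne\emptyset$, then $\Gamma_W$ maps onto $\Gamma/\Gamma'$. The
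extension in (1) can be chosen in $\Gamma'\cap\Gamma_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the complements in $U$ of $W$ and of its image are non-empty and
have the same class. For (2), add to $W$ a non-empty proper subset of
$U\setminus W$ of class $[\X]-[W]$.

For (3), let $g\in\Gamma_{U\cup W}$ and $D=U\setminus W$. If
$g(W)\subset D$, then by (1) an element of $\Gamma_U$ moves $g(W)$ into
$W$. So we may assume that $g(W)$ meets $W$, that is,
$g(D)\cap W\ne W$. Some $h\in\Gamma_W$ then moves $g(D)\cap W$ onto a
proper subset of $U\cap W$, and we have $hg(D)\subsetneq U$. Choose
$h'\in\Gamma_U$ equal to $hg$ on $D$. Then $h'^{-1}hg\in\Gamma_W$.

By (3), $\Gamma$ is generated by subgroups $\Gamma_D$ with $D\ne\X$. By
(1), each of them is conjugate into $\Gamma_W$. This proves the first claim
of (4). For the second, multiply the extension on the right by a suitable
element of $\Gamma_{U\setminus W}$.
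\end{proof}

\subsection{Finiteness conditions}

A \emph{$\G$-module} is a covariant functor from the category of non-empty
clopen sets and embeddings to abelian groups. Let $P_W(U)$ be the free
abelian group on the embeddings $W\arr U$. The modules $P_W$ are projective
by Yoneda's lemma. Their direct sums are called \emph{free}, and quotients
of their finite direct sums are \emph{finitely generated}. The module $\F$
is given by $\F(U)=C(U, \Z)$, where an embedding transports a function and
extends it by zero.

A $\G$-module, or a module over a group, is of \emph{type $FP_n$} if it has
a free resolution that is finitely generated in degrees $\le n$. A group is
of type $FP_n$ if its trivial module $\Z$ is. For groups, $FP_1$ and $F_1$
both mean finite generation, and $F_n$, for $n\ge 2$, is equivalent to
$FP_n$ together with finite presentation. These conditions are invariant
under passing to subgroups and overgroups of finite index.

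All complexes are non-negatively graded. An augmented complex $C\arr M$ is
\emph{exact below $m$} if $C_m\arr\cdots\arr C_0\arr M\arr 0$ is exact.

\begin{lemma}
\label{lem:shift}
Let $C\arr M$ be a complex of modules $C_j$ of type $FP_\infty$, exact
below $m\ge 1$. Then $M$ is of type $FP_m$. It is of type $FP_{m+1}$ if and
only if $H_m(C)$ is finitely generated.
\end{lemma}

\begin{proof}
A quotient of a module of type $FP_\infty$ is of type $FP_{k+1}$ if and
only if the kernel is of type $FP_k$ (see~\cite[Proposition~1.4]{bieri};
the proof for $\G$-modules is the same). So $M$ is of type $FP_{m+k}$ if
and only if $dC_m$ is of type $FP_k$. For $k=0$ this always holds. For
$k=1$ it means that the module of $m$-cycles is finitely generated, and the
submodule $dC_{m+1}$ is always finitely generated.
\end{proof}

The next lemma is Brown's criterion~\cite{brown87}, stated for modules.

\begin{lemma}
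\label{lem:brown}
Let a free resolution $C\arr M$ be the union of subcomplexes
$C^1\subset C^2\subset\cdots$ of finitely generated free modules, with
$C^1_0\arr M$ onto. Then $M$ is of type $FP_n$ if and only if for every $r$
there is $r'\ge r$ such that all reduced cycles of $C^r$ of degree less
than $n$ are boundaries in $C^{r'}$.
\end{lemma}

\begin{proof}
Let $E\arr M$ be a free resolution, finitely generated in degrees $\le k$.
Choose chain maps $\phi:E\arr C$ and $\theta:C\arr E$ over $M$, with
$1-\phi\theta=dh+hd$ and $1-\theta\phi=dh'+h'd$.

Suppose that $k=n$. Given $r$, choose $r'$ such that $C^{r'}$ contains
$\phi(E_{\le n})$ and $h(C^r_{<n})$. A reduced cycle $z\in C^r_{<n}$
satisfies $\theta z=de$ for some $e$, so $z=d(\phi e+hz)$ bounds in
$C^{r'}$.

Conversely, suppose that the condition holds and $k<n$. Choose $r$ with
$\phi(E_k)\subset C^r$, and take the corresponding $r'$. A reduced cycle
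$z\in E_k$ satisfies $\phi z=dc$ with $c\in C^{r'}$, so
$z=d(\theta c+h'z)$. Thus the reduced $k$-cycles form the finitely
generated module $d(\theta C^{r'}_{k+1}+h'E_k)$, and $M$ is of type
$FP_{k+1}$. Now use induction, starting from $k=0$.
\end{proof}

\subsection{Subgroups containing the commutator subgroup}

\begin{theorem}
\label{th:commutator}
Let $n\ge 1$, and suppose that $\Gamma_D$ is of type $FP_n$ (respectively,
$F_n$) for some $D\ne\emptyset$. Then $N_U=N\cap\Gamma_U$ is of the same
type for all $U$ and all $N$ such that $\Gamma'\le N\le\Gamma$.
\end{theorem}

\begin{proof}
It is enough to treat $D=\X$. Indeed, this case, applied to the restriction
of $\G$ to $D$ and to a copy of $\X$ inside $D$, shows that $\Gamma$ has
the given type. Replacing $N$ by an overgroup of finite index, we assume
that $N$ is the kernel of an epimorphism $\chi:\Gamma\arr\Z^r$. Let
$U\ne\emptyset$.

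We first show that
\begin{itemize}
\item[$(*)$] if $W\subsetneq U$, then $N_W\le H\le N_U$ for some
$H\cong\Gamma$.
\end{itemize}
Take $W'$ as in Lemma~\ref{lem:basic}(2). Apply Lemma~\ref{lem:basic}(4) to
$r$ disjoint subsets of $U\setminus W'$. We get a homomorphism
$\sigma:\Z^r\arr\Gamma_{U\setminus W'}$ with $\chi\sigma=1$. Then
$g\mapsto g\,\sigma(\chi(g))^{-1}$ is a monomorphism
$\Gamma_{W'}\arr N_U$ that is the identity on $N_W$. Let $H$ be its image.

Let $\Delta$ be the simplicial complex whose simplices are the finite sets
of embeddings $\X\arr U$ with disjoint images that do not cover $U$.
(Similar complexes appear in~\cite{sw,klmms}.) We claim that $\Delta$ is
contractible. Given a finite subcomplex $L$, partition $U$ into sets $D_i$
so that the image of every vertex of $L$ is a union of parts. Choose a
vertex $v_i$ whose image is a proper subset of $D_i$. Let $L_i$ consist of
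the simplices $s\cup\{v_j:j\in J\}$, where $s$ is empty or a simplex of
$L$, and the images of $s$ miss $D_i$ and all $D_j$, $j\in J$. The
complexes $L_i$ cover $L$. Any intersection of them is a cone, with apex
any of the corresponding $v_i$. By the nerve theorem, their union is
contractible, which proves the claim.

By Lemma~\ref{lem:basic}(4), $N_U$ is transitive on the simplices of each
dimension. The pointwise stabilizer of a simplex is $N_{W}$, where $W$ is
the complement of its images.

We prove the statement for $FP_n$ by induction on $n$, for all $U$ at once.
A module $M$ over a group is of type $FP_n$ if and only if
$E^j(M)=\varinjlim\Ext^j(M, M_i)$ vanishes for all $j\le n$ and all
directed systems $(M_i)$ with zero limit~\cite[Theorem~1.3]{bieri}. By the
inductive hypothesis (which is not needed for $n=1$), the $N_U$-modules
$C_k=C_k(\Delta)$ are of type $FP_{n-1}$. They resolve $\Z$, so dimension
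shifting shows that $E^j$ vanishes on the kernel of $C_0\arr\Z$ for $j<n$.
Hence $E^j(\Z)\arr E^j(C_0)$ is injective for $j\le n$. But
$C_0=\Z[N_U/N_W]\arr\Z$ factors through $\Z[N_U/H]$, where $H$ is given by
$(*)$, and this module is of type $FP_n$. So $E^j(\Z)=0$ for $j\le n$.

Suppose finally that $\Gamma$ is finitely presented. The edge stabilizers
are finitely generated by the case $n=1$. Brown's presentation for an
action on a simply connected complex~\cite[Theorem~1]{brown84} therefore
obtains $N_U$ from the vertex stabilizer $N_W$ by adding finitely many
generators and finitely many relations. Add the same generators and
relations to $H$. We get a finitely presented group $\widetilde N$ and
homomorphisms $N_U\arr\widetilde N\arr N_U$ whose composition is the
identity. A retract of a finitely presented group is finitely presented.
\end{proof}

\section{Algebras of tilings}
\label{s:algebras}

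\subsection{Free algebras}

Let $\B$ be a Boolean algebra of clopen subsets of a clopen set. In this
subsection and the next one, all sets belong to $\B$, the group $\F(U)$
consists of the $\B$-measurable functions $U\arr\Z$, and $\G$ plays no
role.

Consider a set of \emph{tiles} $z$, each with a degree $|z|\ge 0$ and a
non-empty support $\supp z\in\B$. Let $T(U)$ be the graded abelian group
spanned by the monomials $z_1\cdots z_k$ such that
$U=\bigsqcup_i\supp z_i$, subject only to the rule
$zz'=(-1)^{|z||z'|}z'z$. No tile occurs twice in a monomial, so $T(U)$ is a
free abelian group. We have $T(\emptyset)=\Z$, and products
$T(U)\otimes T(W)\arr T(U\sqcup W)$ for disjoint $U$ and $W$. Let
$\epsilon:T(U)\arr\Z$ send the monomials of degree $0$ to $1$ and the
other monomials to $0$.

\begin{defi}
A \emph{free algebra} is such a family $T$ together with differentials
$d:T(U)\arr T(U)$ of degree $-1$ that satisfy $d^2=0$, $\epsilon d=0$, and
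$d(ab)=(da)b+(-1)^{|a|}a\,db$. It is \emph{exact below $m$} if all the
complexes $\epsilon:T(U)\arr\Z$ are, and \emph{acyclic} if this holds for
all $m$.
\end{defi}

Given a reduced cycle $c\in T(U)$, we can adjoin a tile $z$ with support
$U$ and $dz=c$. Adjoining tiles degree by degree, we can extend any free
algebra to an acyclic one. If the algebra is exact below $m$, only tiles of
degree greater than $m$ are needed.

\subsection{Linearization}

Let $\Omega T(U)$ be the graded free abelian group with one generator
$\langle z\rangle$ of degree $|z|$ for every tile $z$ with
$\supp z\subset U$. For $W\subset U$, define $\delta:T(W)\arr\Omega T(U)$
by the rules
\[\delta z=\langle z\rangle,\qquad
\delta(ab)=\epsilon(a)\delta b+\epsilon(b)\delta a,\]
and put $d\langle z\rangle=\delta(dz)$. The Leibniz rule gives
$d\delta=\delta d$, so $\Omega T(U)$ is a complex. Define
\[\eta:\Omega T(U)\arr\F(U),\qquad
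\eta\langle z\rangle=\epsilon(z)1_{\supp z}.\]
Then $\eta\delta a=\epsilon(a)1_W$ for $a\in T(W)$, so that $\eta d=0$.

A multiplicative family of chain maps $\theta:T(W)\arr T'(W)$ preserving
$\epsilon$ induces the chain map $\langle z\rangle\mapsto\delta\theta z$
from $\Omega T(U)$ to $\Omega T'(U)$. This construction is functorial.

\begin{proposition}
\label{pr:cotangent}
If $T$ is acyclic, then $\eta:\Omega T(U)\arr\F(U)$ is a resolution.
\end{proposition}

\begin{proof}
Suppose first that $\B$ is finite. The differential does not decrease the
number of factors of a monomial. For $W\ne\emptyset$, let $T^{\ge k}(W)$ be
the subcomplex spanned by the monomials with at least $k$ factors, and put
$I(W)=T(W)/T^{\ge 2}(W)$. Then $T^{\ge k}(W)/T^{\ge k+1}(W)$ is the direct
sum of the complexes $I(W_1)\otimes\cdots\otimes I(W_k)$ over all
partitions of $W$ into $k$ parts.

If $W$ is an atom, then $I(W)=T(W)$. We claim that $I(W)$ has zero homology
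if $W$ consists of $l\ge 2$ atoms $W_i$. By induction on $l$, the quotients
above have zero homology for $2\le k<l$. So
$T^{\ge l}(W)\arr T^{\ge 2}(W)$ is a quasi-isomorphism. Both
$T^{\ge l}(W)=\bigotimes_iT(W_i)$ and $T(W)$ are mapped
quasi-isomorphically to $\Z$ by $\epsilon$. Hence
$T^{\ge 2}(W)\arr T(W)$ is a quasi-isomorphism, as claimed.

Filter $\Omega T(U)$ by the number of atoms in $\supp z$. The quotients are
direct sums of the complexes $I(W)$, $W\subset U$. So $\Omega T(U)$ is
quasi-isomorphic to its subcomplex $\bigoplus_WT(W)$, where $W$ runs
through the atoms of $U$, and this subcomplex resolves $\F(U)$.

Now let $\B$ be arbitrary. The map $\eta$ is onto, because every
$\epsilon$ is. Let $\omega\in\Omega T(U)$ be a reduced cycle. Take the
tiles occurring in $\omega$, the tiles occurring in their boundaries, and
so on. This is a finite set, and it generates a free algebra $T_1$ over a
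finite Boolean algebra of subsets of $U$. Extend $T_1$ to an acyclic free
algebra $T_2$ over the same Boolean algebra. Since $T$ is acyclic, the
inclusion $T_1\arr T$ extends to $\theta:T_2\arr T$. Namely, send a new
tile of degree $0$ to an element with $\epsilon=1$, and then, by induction
on the degree, send a new tile $z$ to a chain with boundary $\theta(dz)$.
The cycle $\omega$ bounds in $\Omega T_2(U)$ by the finite case, hence it
bounds in $\Omega T(U)$.
\end{proof}

\begin{proposition}
\label{pr:hurewicz}
If $T$ is exact below $m\ge 1$, then $\Omega T(U)\arr\F(U)$ is exact below
$m$, and $\delta:H_m(T(U))\arr H_m(\Omega T(U))$ is an isomorphism.
\end{proposition}

\begin{proof}
Extend $T$ to an acyclic algebra $T'$ by tiles of degree greater than $m$.
The complexes $\Omega T(U)$ and $\Omega T'(U)$ agree in degrees $\le m$, so
the first claim follows from Proposition~\ref{pr:cotangent}. By the same
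proposition and the long exact sequences, it remains to show that the
surjection
\[\delta:T'(U)/T(U)\arr\Omega T'(U)/\Omega T(U)\]
is an isomorphism on $H_{m+1}$. Its kernel $J$ is zero in degrees $\le m$.
In degree $m+1$ the source is the direct sum, over the new tiles $z$ of
degree $m+1$, of the groups $z\cdot T(U\setminus\supp z)_0$. The map is
$za\mapsto\epsilon(a)\langle z\rangle$. So $J_{m+1}$ is spanned by the
elements $za$ with $\epsilon(a)=0$. Since $T$ is exact below $1$, we have
$a=db$ with $b\in T(U\setminus\supp z)_1$. Then $zb$ lies in $J$, and
$d(zb)=(dz)b\pm za$, where $(dz)b\in T(U)$. Thus
$H_{m+1}(J)=H_m(J)=0$.
\end{proof}

\subsection{Equivariant algebras}

Now let $\B$ consist of all clopen subsets of $\X$. Take a set of
\emph{prototiles} $s$, each with a degree and a non-empty support $U_s$.
As tiles we take all pairs $\phi s$, where $\phi:U_s\arr\X$ is an
embedding. The tile $\phi s$ has degree $|s|$ and support $\phi(U_s)$, and
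we identify $s$ with the tile given by the inclusion. Every isomorphism
$\phi:U\arr W$ acts on tiles by composition, and so defines a map
$T(U)\arr T(W)$.

A \emph{$\G$-algebra} is a free algebra on these tiles such that
$d(\phi s)=\phi(ds)$. It is \emph{finite} if it has finitely many
prototiles. For a $\G$-algebra $T$, each $T(U)$ is a complex of
$\Gamma_U$-modules and $\delta$ is equivariant. Moreover,
$\Omega T\arr\F$ is a complex of free $\G$-modules, with one summand
$P_{U_s}$ for every prototile $s$.

\begin{corollary}
\label{cor:step}
Let $T$ be a finite $\G$-algebra, exact below $m\ge 1$. If the $\G$-module
$H_m(\Omega T)$ is finitely generated, then $T$ can be made exact below
$m+1$ by adjoining finitely many prototiles of degree $m+1$.
\end{corollary}

\begin{proof}
By Proposition~\ref{pr:hurewicz}, there are finitely many cycles
$c_i\in T(U_i)$ such that the classes of $\delta c_i$ generate
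$H_m(\Omega T)$. Adjoin prototiles $s_i$ with $ds_i=c_i$. The new algebra
$T'$ is exact below $m$, and $H_m(\Omega T')=0$. By the same proposition,
$H_m(T'(U))=0$ for all $U$.
\end{proof}

\section{The finiteness criterion}
\label{s:criterion}

\subsection{The initial algebra}

In this subsection and the next one we assume that $\Gamma$ and $K$ are
finitely generated. By Theorem~\ref{th:commutator}, all the groups
$\Gamma_U$ are then finitely generated.

Choose non-empty sets $U_0, \ldots, U_p$ whose classes generate $K$ as a
monoid, with $[U_0]=0$. Let $x_0, \ldots, x_p$ be prototiles of degree $0$
with these supports. A monomial in the tiles $\phi x_i$ is called a
\emph{tiling} of its support. Its \emph{type} is the vector
$a\in\N^{p+1}$ that counts the copies of each $x_i$. Define
$\kappa:\N^{p+1}\arr K$ by $\kappa(e_i)=[U_i]$, where $e_i$ are the basis
vectors. A non-empty set $U$ has a tiling of type $a$ if and only if
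$a\ne 0$ and $\kappa(a)=[U]$. Any two tilings of the same type are related
by an isomorphism of their supports.

By Dickson's lemma, every subset of $\N^k$ has finitely many minimal
elements. So the kernel of a homomorphism from $\N^k$ to a group is
generated as a monoid by the finite set of its minimal non-zero elements.
Let $\mathcal A$ be this set for $\kappa$. Let $\mathcal R$ be a finite
generating set of the monoid $\{(a, b):\kappa(a)=\kappa(b)\}$.

A \emph{move} between two tilings $\tau, \tau'$ of the same set is a
prototile of degree $1$ with boundary $\tau-\tau'$. Let $T^0$ be the finite
$\G$-algebra generated by $x_0, \ldots, x_p$ and the following moves.
\begin{itemize}
\item[(\textbf{R})] For $a\in\mathcal A$, a move $y_a$ with
$dy_a=\tau_a-x_0$, where $\tau_a$ is a tiling of $U_0$ of type $2a$.
\item[(\textbf{S})] For every $i$, a move between $x_i$ and a tiling of
$U_i$ of type $e_0+e_i$.
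\item[(\textbf{T})] For $(a, b)\in\mathcal R$, a move between tilings of
types $a+e_0$ and $b+e_0$.
\item[(\textbf{G})] For every $i$ and every $g$ in a finite generating set
of $\Gamma_{U_i}$, a move between $gx_i$ and $x_i$.
\end{itemize}

\begin{proposition}
\label{pr:connected}
The algebra $T^0$ is exact below $1$.
\end{proposition}

\begin{proof}
Call two tilings of $U\ne\emptyset$ equivalent if they are connected by a
sequence of copies of moves, each applied to a part of the tiling. The
equivalence classes form a basis of $H_0(T^0(U))$, so we have to show that
there is only one class.

By (\textbf{S}), every class contains a tiling of type $a+e_0$ with
$a\ne 0$. By (\textbf{T}), it then contains a tiling of type $b+e_0$ for
every $b$ with $\kappa(b)=\kappa(a)$. Hence $\Gamma_U$ is transitive on the
classes.

Let $\tau=z_0z_1\cdots z_k$ be a tiling of $U$, where $k\ge 1$ and $z_0$ is
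a copy of $x_0$. Put $W_j=\supp z_0\cup\supp z_j$. By (\textbf{S}), the
tiling $z_0z_j$ of $W_j$ is equivalent to a single tile. By (\textbf{G}),
the class of this tile is fixed by $\Gamma_{W_j}$. So the groups
$\Gamma_{W_1}, \ldots, \Gamma_{W_k}$ fix the class of $\tau$. They generate
$\Gamma_U$ by Lemma~\ref{lem:basic}(3).
\end{proof}

\subsection{Filtration by weight}

\begin{proposition}
\label{pr:finitetype}
Let $T$ be a $\G$-algebra obtained from $T^0$ by adjoining finitely many
prototiles of positive degree. For all $U\ne\emptyset$ and $m$ there is a
subcomplex $C\subset T(U)$ of $\Gamma_U$-modules of type $FP_\infty$ such
that $H_j(C)\arr H_j(T(U))$ is an isomorphism for $j\le m$.
\end{proposition}

\begin{proof}
Give the prototiles $x_i$ weight $1$, and give $y_a$ the weight equal to
the number of tiles of $\tau_a$, which is at least $2$. Call all other
prototiles, and their copies, \emph{extra}. They have positive degree. By
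induction on the degree, give each extra prototile a positive integer
weight greater than the weights of all monomials in its boundary. Here a
tile has the weight of its prototile, and weight is additive on monomials.

The monomials of weight at most $w$ span a subcomplex $T_w\subset T(U)$. Up
to sign, two monomials of $T(U)$ with the same multiset of prototiles lie
in one $\Gamma_U$-orbit. An element of $\Gamma_U$ that fixes every tile of
a monomial is trivial, so the stabilizers are finite. Hence $T_w$ is a
finite sum of modules induced from rank one modules of finite subgroups,
and these are of type $FP_\infty$. It is now enough to prove that
\begin{equation}
\label{eq:vanishing}
H_j(T_w/T_{w-1})=0\quad\text{for $j\le m+1$ and all sufficiently large $w$.}
\end{equation}

On $T_w/T_{w-1}$ the differential kills the extra tiles and sends
$\phi y_a$ to $\phi\tau_a$. Replacing every factor $\phi y_a$ of a monomial
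by $\phi\tau_a$, we get a monomial $\pm\mu\tau$ of weight $w$, where $\mu$
is a product of extra tiles and $\tau$ is a tiling. So $T_w/T_{w-1}$ is a
direct sum of complexes indexed by the pairs $(\mu, \tau)$.

Let $L_\tau$ be the finite flag complex whose vertices are the tiles
$\phi y_a$ such that $\phi\tau_a$ is a part of $\tau$, two vertices being
adjacent when their supports are disjoint. The summand indexed by
$(\mu, \tau)$ is the augmented chain complex of $L_\tau$, with
$k$-simplices in degree $|\mu|+k+1$.

Only the summands with $|\mu|\le m+1$ matter for~\eqref{eq:vanishing}. For
them $\mu$ has at most $m+1$ factors. So the weight of $\mu$ is bounded,
and the type of $\tau$ lies in one of finitely many fibers of $\kappa$.
Every element of a fiber is the sum of one of its finitely many minimal
elements and of elements of $\mathcal A$. Let $l$ be the largest weight of
the prototiles $y_a$, and put $q=l(m+1)+1$. If $w$ is large enough, then
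the type of $\tau$ is coordinatewise at least $2qa$ for some
$a\in\mathcal A$. Then $L_\tau$ has pairwise adjacent vertices
$v_1, \ldots, v_q$.

We finish with an argument from~\cite{bf}. The support of any vertex of
$L_\tau$ meets the supports of at most $l$ of the $v_i$. So every simplex
of dimension at most $m$ lies in the closed star of some $v_i$. Since
$L_\tau$ is a flag complex, all intersections of these stars are cones, and
their union is contractible. Hence the reduced homology of $L_\tau$
vanishes in dimensions $\le m$, which proves~\eqref{eq:vanishing}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:criterion}}

One more lemma is needed for the implication (2)$\Rightarrow$(1) when $K$
is infinite.

\begin{lemma}
\label{lem:generation}
Let $C\arr\F$ be a complex of finitely generated free $\G$-modules, exact
below $m\ge 1$. Then the module $H_m(C)$ is generated by its values on
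finitely many sets.
\end{lemma}

\begin{proof}
Suppose that $U$ is not isomorphic to any of the finitely many sets $W$
such that $P_W$ is one of the summands of $C_0, \ldots, C_m$. For a
$\G$-module $M$, let $\Lambda(M)$ be the augmented complex
\[\cdots\arr\bigoplus_{W_0\subsetneq W_1\subsetneq U}M(W_0)\arr
\bigoplus_{W_0\subsetneq U}M(W_0)\arr M(U)\arr 0\]
of the poset of non-empty proper clopen subsets of $U$, with coefficients
in $M$. The functor $\Lambda$ is exact.

For $\emptyset\ne D\subsetneq U$, let $\Lambda_D$ be the augmented chain
complex of the poset $\{W':D\subset W'\subsetneq U\}$. It is exact, since
the poset has a least element. If $W$ is not isomorphic to $U$, then
$\Lambda(P_W)$ is the direct sum of the complexes $\Lambda_{\phi(W)}$ over
all embeddings $\phi:W\arr U$. The complex $\Lambda(\F)$ is the direct
limit of the sums $\bigoplus_i\Lambda_{D_i}$ over the partitions $\{D_i\}$
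of $U$ with at least two parts. So
$\Lambda(\F), \Lambda(C_0), \ldots, \Lambda(C_m)$ are exact.

Let $Z_j$ be the module of reduced $j$-cycles, and put $Z_{-1}=\F$. The
exact sequences $0\arr Z_j\arr C_j\arr Z_{j-1}\arr 0$, for $0\le j\le m$,
show that $\Lambda(Z_m)$ is exact. Thus $Z_m(U)$ is spanned by the images
of the groups $Z_m(W_0)$ with $W_0\subsetneq U$. By
Lemma~\ref{lem:basic}(2), each inclusion $W_0\arr U$ factors through $\X$.
So $Z_m$ is generated by its values on $\X$ and on the excluded sets $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Conditions (2) and (3) are equivalent by Theorem~\ref{th:commutator}. The
homomorphisms $\F(U)\arr K$, $1_W\mapsto[W]$, are onto and invariant under
embeddings. So (1) also implies that $K$ is finitely generated, and the
algebra $T^0$ is defined under either of the conditions (1) and (2).

Assume one of these two conditions. Let $T$ be obtained from $T^0$ by
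adjoining finitely many prototiles of positive degree, and suppose that $T$
is exact below $m$, where $1\le m<n$. By Proposition~\ref{pr:hurewicz},
$\Omega T\arr\F$ is exact below $m$. We claim that $H_m(\Omega T)$ is
finitely generated.

Under condition (1), this is Lemma~\ref{lem:shift}. Under condition (2),
every $\Gamma_U$ is of type $FP_{m+1}$ by Theorem~\ref{th:commutator}.
Proposition~\ref{pr:finitetype} and Lemma~\ref{lem:shift} then show that
$H_m(T(U))\cong H_m(\Omega T(U))$ is a finitely generated
$\Gamma_U$-module for every $U$. The claim follows from
Lemma~\ref{lem:generation}.

By Proposition~\ref{pr:connected}, Corollary~\ref{cor:step}, and induction
on $m$, we can choose $T$ to be exact below $n$.
Proposition~\ref{pr:hurewicz} now shows that $\F$ is of type $FP_n$.
Proposition~\ref{pr:finitetype} for $U=\X$, together with
Lemma~\ref{lem:shift}, shows that $\Gamma$ is of type $FP_n$.
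\end{proof}

\section{Contracting groups and expanding maps}
\label{s:contracting}

We resolve $\F$ using mapping cones of operators $1-\psi$, where $\psi$ is
subdivision. Cones of this kind compute homology of self-similar groupoids
in~\cite{ms}, and Rips complexes with the section maps serve as models of
expanding maps in~\cite{nekmodels}. We use the fact that $1-\psi$ is
invertible when $\psi$ is locally nilpotent. It is applied to finiteness
properties of ascending HNN extensions in~\cite{openai}.

\subsection{Self-similar groups}

Let $G$ and $A$ be as in Theorem~\ref{th:automata}. Let $\G$ be the
pseudogroup on $X^\omega$ generated by $G$ and the maps $S_x$. It is purely
infinite, and its full group is $\V_G$. The group $K$ is generated by
$[X^\omega]$. The group $\V_G$ is generated by the Higman-Thompson group
and the copies $S_xgS_x^{-1}\in\Gamma_{xX^\omega}$ of the elements
$g\in A$, for one letter $x$, see the proof of~\cite[Theorem~5.9]{nek}. So
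$\V_G$ is finitely generated, and Theorem~\ref{th:criterion} applies.

\begin{proof}[Proof of Theorem~\ref{th:automata}]
The group $G$ acts on $R_r$ by right translations. This action is free on
the basis, with finitely many orbits in each degree. It also acts freely,
by composition on the right, on the set of embeddings $b:X^\omega\arr U$.
Let $B^r(U)$ be the quotient of $P_{X^\omega}(U)\otimes R_r$ by the
relations $bg\otimes zg=b\otimes z$. Then $B^r$ is a complex of finitely
generated free $\G$-modules, and $B^r(U)$ is a direct sum of copies of
$R_r$ indexed by the orbits $bG$. Put
\[\psi(b\otimes z)=\sum_{x\in X}bS_x\otimes z|_x.\]
This is a well defined chain map, because $gS_x=S_{g(x)}g|_x$ and
$(zg)|_x=z|_{g(x)}g|_x$. Let $C^r$ be the mapping cone of
$1-\psi:B^r\arr B^r$. It is a complex of finitely generated free modules.
We augment it by the map $C^r_0=B^r_0\arr\F$ that sends $b\otimes(g)$ to
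$1_{b(X^\omega)}$.

Let $B'\subset B^r(U)$ be the direct sum of the complexes $S_u\otimes R_r$
over all words $u$ with $uX^\omega\subset U$. It is $\psi$-invariant. For
every embedding $b$ and all long words $v$, the map $bS_v$ is of the form
$S_ug$. So $\psi$ is locally nilpotent on $B^r(U)/B'$, and $1-\psi$ is
invertible there. On $B'$ the map $\psi$ increases $|u|$ by one. Hence
$1-\psi$ is injective on $B'$, and its cokernel is the direct limit along
$\psi$. It follows that the reduced homology of $C^r(U)\arr\F(U)$ is
\begin{equation}
\label{eq:limit}
\varinjlim_k\bigoplus_{u\in X^k,\ uX^\omega\subset U}\widetilde H_*(R_r),
\end{equation}
where a class $z$ at $u$ is sent to the sum of the classes $z|_x$ at $ux$.

The union of the complexes $R_r$ is acyclic, so the union of the $C^r$ is a
free resolution of $\F$. The class of a cycle $z$ at $u$ vanishes
in~\eqref{eq:limit} for $r'$ if and only if $z|_v$ bounds in $R_{r'}$ for
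all long $v$. So the condition of the theorem is the condition of
Lemma~\ref{lem:brown}. It remains to apply Theorem~\ref{th:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(1)]
The nucleus $\nuke$ is symmetric, contains $1$, and is closed under
sections. Replacing $G$ by $\langle\nuke\rangle$ does not change $\V_G$, so
we may take $A=\nuke$. Let $z$ be a reduced cycle of $R_r$, and let
$Y\subset G$ be the finite set of its entries. By~\eqref{eq:sections}, for
all long $v$ we have $g|_v(h|_v)^{-1}\in\nuke$ for all $g, h\in Y$. Then
$z|_v$ lies in the complex of all tuples of elements of $Y|_v$, which is an
acyclic subcomplex of $R_1$.

By Theorem~\ref{th:automata}, $\V_G$ is of type $FP_n$ for all $n$. It is
finitely presented by~\cite[Theorem~5.9]{nek}, hence it is of type
$F_\infty$. Theorem~\ref{th:commutator} gives the statement for all $N$.
\end{proof}

\subsection{Rational similarity groups}

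We recall the definitions of~\cite{bbmz}. Let $\Sigma$ be the space of
infinite paths in a finite directed graph, assumed to have no isolated
points and no sinks. Write $o(\alpha)$ and $t(\alpha)$ for the origin and
the terminus of a finite path. The \emph{cone} of $\alpha$ is the set of
paths beginning with $\alpha$. If $t(\alpha)=t(\beta)$, then the map
$\alpha\omega\mapsto\beta\omega$ is a \emph{canonical similarity}. The
\emph{local action} $g|_\alpha$ of an injective map $g$ is defined by
$g(\alpha\omega)=\beta\,g|_\alpha(\omega)$, where $\beta$ is the longest
common prefix of the image of the cone of $\alpha$.

A \emph{rational similarity group} is a group of homeomorphisms of a
non-empty clopen set $E\subset\Sigma$ with two properties. Each element has
finitely many different local actions, and each canonical similarity
between cones properly contained in $E$ extends to an element of the group.
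The group is \emph{full} if it contains every homeomorphism of $E$ that
locally agrees with its elements. It is \emph{contracting} if the following
two conditions hold. First, the graph has an \emph{irreducible core}: a
strongly connected induced subgraph, not a cycle, in which all long paths
end. Second, one finite set contains $g|_\alpha$ for every element $g$ and
all but finitely many $\alpha$. By~\cite[Theorem~B]{bbmz}, full contracting
rational similarity groups are finitely presented.

\begin{defi}
\label{def:cones}
A \emph{contracting system of cones} for a pseudogroup $\G$ consists of a
non-empty finite directed graph, non-empty clopen sets $U_v$ for its
vertices, embeddings $S_e:U_{t(e)}\arr U_{o(e)}$ for its edges, and a
finite set $\nuke$ of embeddings $U_v\arr U_{v'}$. Writing
$S_\alpha=S_{e_1}\cdots S_{e_k}$ for a path $\alpha=e_1\ldots e_k$, we
require the following.
\begin{enumerate}
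\item Each $U_v$ is the disjoint union of the images of $S_e$, $o(e)=v$.
\item The diameter of the image of $S_\alpha$ tends to $0$ as
$|\alpha|\to\infty$.
\item If $\phi:U_v\arr U_{v'}$ is an embedding, then for all sufficiently
long paths $\alpha$ from $v$ we have $\phi S_\alpha=S_\beta q$, where
$\beta$ is a path from $v'$ and $q:U_{t(\alpha)}\arr U_{t(\beta)}$ belongs
to $\nuke$.
\end{enumerate}
\end{defi}

The vertices $v, v'$ are regarded as part of the data of an embedding
$U_v\arr U_{v'}$.

\begin{theorem}
\label{th:cones}
If a purely infinite pseudogroup has a contracting system of cones, then
every group between $\Gamma'$ and $\Gamma$ is of type $F_\infty$.
\end{theorem}

\begin{proof}
The conditions remain true for a strongly connected component with no
outgoing edges, so we assume that the graph is strongly connected.
Conditions (1) and (2) identify $U_v$ with the space of infinite paths from
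$v$, and $S_\alpha$ with the map $\omega\mapsto\alpha\omega$. The graph is
not a cycle, since $U_v$ is infinite. By (3), all but finitely many local
actions of an element of $\Gamma_{U_v}$ are obtained from elements of
$\nuke$ by deleting the common prefix of the image. Together with
Lemma~\ref{lem:basic}(1), this shows that $\Gamma_{U_v}$ is a full
contracting rational similarity group. So it is finitely presented, and so
is $\Gamma$, by Theorem~\ref{th:commutator}. By
Theorems~\ref{th:criterion} and~\ref{th:commutator}, it remains to show
that $\F$ is of type $FP_\infty$.

A \emph{chart} on a non-empty set $W$ is a vertex $v$ together with an
embedding $\phi:W\arr U_v$. Two charts $\phi, \phi'$ are \emph{equivalent}
if $\phi'\phi^{-1}$ is locally of the form $S_\beta S_\alpha^{-1}$, where
$\alpha$ and $\beta$ start at the vertices of $\phi$ and $\phi'$,
respectively, and $t(\alpha)=t(\beta)$. Let $Q(W)$ be the set of
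equivalence classes. It is non-empty, since $\G$ is purely infinite. An
embedding $b:W'\arr W$ induces a map $b^*:Q(W)\arr Q(W')$. Let
$1_v\in Q(U_v)$ be the class of the identity chart. Then
$S_\alpha^*1_{o(\alpha)}=1_{t(\alpha)}$.

Let $C_k(U)$ be the direct limit of the groups
$\bigoplus_i\Z[Q(W_i)^{k+1}]$ over all partitions $\{W_i\}$ of $U$, where
the maps restrict a tuple to the parts of a finer partition. Thus $C_k(U)$
is generated by symbols $[W, y]$, with $W\subset U$ and
$y=(y_0, \ldots, y_k)\in Q(W)^{k+1}$, that are additive under partitions of
$W$. The $C_k$ are $\G$-modules. With the simplicial differential they form
a resolution of $\F$, since $C_*(U)$ is a direct limit of direct sums of
chain complexes of full simplices. By Lemma~\ref{lem:shift}, it is enough
to prove that each $C_k$ is of type $FP_\infty$.

Fix $k$. A \emph{state} is a pair $(v, y)$ with $y\in Q(U_v)^{k+1}$ and
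$y_0=1_v$. Let $P$ be the free module with one generator
$\langle v, y\rangle\in P(U_v)$ for every state. Define $\psi:P\arr P$ and
$\pi:P\arr C_k$ by
\[\psi\langle v, y\rangle=\sum_{o(e)=v}S_e\langle t(e), S_e^*y\rangle,
\qquad\pi\langle v, y\rangle=[U_v, y].\]
We claim that the sequence
\begin{equation}
\label{eq:presentation}
0\arr P\xrightarrow{\ 1-\psi\ }P\xrightarrow{\ \pi\ }C_k\arr 0
\end{equation}
is exact. If $c=\psi c$, then $c=\psi^jc$ for all $j$. By (2), the
embeddings occurring in $\psi^jc$ have images of arbitrarily small
diameter, so $c=0$. Clearly $\pi(1-\psi)=0$.

Let us construct an inverse of the map from the cokernel of $1-\psi$ to
$C_k$. Given $[W, y]$, choose a chart $\phi:W\arr U_v$ in the class $y_0$,
and partition $\phi(W)$ into images of maps $S_\alpha$ with $o(\alpha)=v$.
Put $b_\alpha=\phi^{-1}S_\alpha$. Then $(t(\alpha), b_\alpha^*y)$ is a
state, and we send $[W, y]$ to
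\[\sum_\alpha b_\alpha\langle t(\alpha), b_\alpha^*y\rangle.\]
Replacing a path $\alpha$ by all its extensions by one edge does not change
this sum in the cokernel. So it does not depend on the partition. If
$\phi'$ is an equivalent chart and the paths $\alpha$ are long, then
$\phi'\phi^{-1}S_\alpha=S_\beta$ with $t(\beta)=t(\alpha)$, so $\phi'$
gives the same sum. The sum is additive in $W$, and $\pi$ maps it to
$[W, y]$. For the symbol $\pi(b\langle v, y\rangle)$, the chart $b^{-1}$
and the path of length zero give back $b\langle v, y\rangle$. This proves
that~\eqref{eq:presentation} is exact.

Let $\mathcal S_0$ be the finite set of states in which $y_1, \ldots, y_k$
are classes of elements of $\nuke$. By (3), for every state $(v, y)$ and
all long paths $\alpha$ from $v$, the state $(t(\alpha), S_\alpha^*y)$ lies
in $\mathcal S_0$. So the set $\mathcal S$ of all such pull-backs of
elements of $\mathcal S_0$, along paths of any length, is finite. It spans
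a finitely generated free $\psi$-invariant submodule $P'\subset P$, and
$\psi$ is locally nilpotent on $P/P'$. Hence $1-\psi$ is invertible on
$P/P'$, and~\eqref{eq:presentation} remains exact with $P'$ in place of
$P$. Thus $C_k$ is of type $FP_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(2)]
Let $\G$ be the pseudogroup on $E$ generated by the given group $\Gamma$.
Every clopen set is a finite disjoint union of cones of paths ending in the
core. Every non-empty clopen set contains arbitrarily many disjoint cones
of paths ending at any given vertex of the core. So $\G$ is purely
infinite.

No edge leaves the core, because all long paths end in it. For every vertex
$v$ of the core choose a path $\alpha_v$ ending at $v$ whose cone $U_v$ is
properly contained in $E$. For an edge $e$ of the core put
$S_e(\alpha_{t(e)}\omega)=\alpha_{o(e)}e\omega$. Conditions (1) and (2) of
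Definition~\ref{def:cones} are clear. Every embedding agrees piecewise with
elements of $\Gamma$, so (3) follows from the contracting condition. Apply
Theorem~\ref{th:cones}.
\end{proof}

\subsection{General expanding maps}

Let $f:\M\arr\M$ be an expanding self-covering of a compact metric space in
which all backward orbits are dense. We recall the definition of $\V_f$
from~\cite[Subsection~5.2]{nek}. Let $T_z$ be the tree of iterated
preimages of a point $z$. If $z$ and $z'$ are close, then the local inverse
branches of the iterates of $f$ give an isomorphism
$S_{z, z'}:T_z\arr T_{z'}$. It moves a vertex of level $k$ by at most
$c\lambda^k|z-z'|$ in $\M$, where $c\ge 1$ and $0<\lambda<1$ are constants.
It is the only isomorphism that moves all vertices by less than a certain
fixed distance. Hence it restricts to isomorphisms of the same form on deep
subtrees, and $S_{z', z''}S_{z, z'}=S_{z, z''}$ if the three points are
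close enough.

Fix a basepoint $z_0$. Let $\G$ be the pseudogroup on the boundary
$\partial T_{z_0}$ generated by the maps
$S_{z, z'}:\partial T_z\arr\partial T_{z'}$, where $z, z'$ are vertices of
$T_{z_0}$ that are close in $\M$. The group $\V_f$ is its full group.

\begin{proof}[Proof of Theorem~\ref{th:main}(3)]
If $f$ is injective, then $\V_f$ is trivial. Otherwise, the points with
several preimages form a non-empty open set. The vertices of every subtree
$T_z$ are dense in $\M$. So every subtree branches, and $\partial T_{z_0}$
is a Cantor set. For the same reason, every $\partial T_u$ embeds into
every $\partial T_z$, so $\G$ is purely infinite.

Let $\rho>0$ be small, and let $Y$ be a finite set of vertices of $T_{z_0}$
that is $\rho$-dense in $\M$. Put $U_y=\partial T_y$ for $y\in Y$. For
every child $z$ of $y$ choose $y'\in Y$ with $|y'-z|\le\rho$, and draw an
edge $e$ from $y$ to $y'$ with $S_e=S_{y', z}$. The paths $\alpha$ of
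length $k$ from $y$ correspond bijectively to the vertices $u$ of level $k$
of $T_y$, in such a way that
\[S_\alpha=S_{t(\alpha), u},\qquad
|t(\alpha)-u|\le c\rho(1+\lambda+\lambda^2+\cdots).\]
Conditions (1) and (2) of Definition~\ref{def:cones} follow.

Let $\phi:U_y\arr U_{y''}$ be an embedding. If $\alpha$ is long, then
$\phi$ agrees on $\partial T_u$ with some $S_{u, u'}$, where $u'$ is a
vertex of $T_{y''}$ and $|u-u'|<\rho$. Let $\beta$ be the path from $y''$
corresponding to $u'$. As $\rho$ is small, we have
$S_\beta^{-1}\phi S_\alpha=S_{t(\alpha), t(\beta)}$. There are finitely many
maps of this form, so (3) holds, and Theorem~\ref{th:cones} applies.
\end{proof}

\section{Reconstruction of the dynamical system from $\V_f'$}

It remains to prove the last claim of Theorem~\ref{th:main}. The argument
is the usual one for full groups, cf.~\cite{matui}. We use M.~Rubin's
theorem~\cite{rubin} in the form given in~\cite[Corollary~7.3]{nek}. Call a
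group of homeomorphisms of a Cantor set \emph{locally transitive} if, for
all $U$ in some basis of the topology, the subgroup of elements supported
in $U$ has a dense orbit in $U$. Then every isomorphism between locally
transitive groups is induced by a homeomorphism.

\begin{theorem}
Let $f_1, f_2$ be expanding self-coverings, of degree at least two, of
compact path connected metric spaces, and let
$\V_{f_i}'\le N_i\le\V_{f_i}$. If $N_1\cong N_2$, then $f_1$ and $f_2$ are
topologically conjugate. Conversely, if $f_1$ and $f_2$ are topologically
conjugate, then $\V_{f_1}'\cong\V_{f_2}'$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:basic}(4), the groups $N_i$ are locally transitive, and
$\V_{f_i}$ is the group of all homeomorphisms that locally agree with
elements of $N_i$. So an isomorphism $N_1\arr N_2$ is induced by a
homeomorphism, and this homeomorphism conjugates $\V_{f_1}$ to $\V_{f_2}$.
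By~\cite[Theorem~7.1]{nek}, the groups $\V_{f_1}$ and $\V_{f_2}$ are
isomorphic if and only if $f_1$ and $f_2$ are topologically conjugate. This
gives both claims.
\end{proof}

The groups $\V_{f_i}'$ are simple by~\cite[Theorem~4.7]{nek}, so the proof
of Theorem~\ref{th:main} is complete.

\end{document}
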